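\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\M}{\overline{\mathcal M}}
\newcommand{\one}{\mathbf 1}
\newcommand{\mm}{\mathfrak m}
\newcommand{\bl}{\boldsymbol\lambda}
\newcommand{\bm}{\boldsymbol\mu}
\newcommand{\W}{\mathsf W}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\begin{center}
{\large\bf Spectra of quantum double ramification hierarchies\\ and the algebra of Young diagrams}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

{\footnotesize
We find the joint spectrum of the quantum double ramification hierarchy of every semisimple cohomological field theory. These hierarchies are deformations of the algebra of cut-and-join operators associated with Young diagrams. All eigenvalues are read off from one equation, which involves only the $R$-matrix, the unit and the row lengths of the diagrams. In every order of the deformation they are shifted symmetric functions. For the quantum KdV hierarchy this proves a conjecture of van Ittersum and Ruzza. We also express through Hurwitz numbers the stationary Gromov--Witten invariants of curves of positive genus twisted by any such theory.
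}

\bigskip

\tableofcontents

\section{Introduction}

The differential operators $\W(\Delta)$ of Mironov, Morozov and Natanzon \cite{MMN} represent the Ivanov--Kerov algebra $A_\infty$ \cite{IK} on polynomials in $p_1,p_2,\dots$. They are diagonal in the Schur basis, and their eigenvalues compute Hurwitz numbers. The same algebra of operators is generated by the Hamiltonians of the quantum Hopf hierarchy \cite{Du}. This is the simplest member of a large family: Buryak and Rossi \cite{BR} attach commuting differential operators to every cohomological field theory. The quantum KdV and intermediate long wave (ILW) hierarchies arise in this way.

Much less was known about the spectra of the other members. Ruzza and Yang \cite{RY} studied the eigenvectors of quantum KdV as deformations of Schur functions. Van Ittersum and Ruzza \cite{IR} computed its eigenvalues to first order in the dispersion parameter. They found shifted symmetric functions, that is, elements of $A_\infty$, and conjectured that this persists in all orders. For ILW there are Bethe equations \cite{Lit,FJMM}, a separate algebraic system in each degree.

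We determine the spectrum, in all orders, for an arbitrary semisimple theory. If its rank is $N$, the eigenvectors are labeled by $N$-tuples of Young diagrams $\lambda^1,\dots,\lambda^N$. The eigenvalues $E_k$ are given by
$$
R(-uz)\sum_{i=1}^N e_i\sum_{j\ge1}\exp\frac{w_i(\lambda^i_j-j+\frac12)}{z}
= z\one+\tau+\sum_{k\ge0}\frac{E_k}{z^{k+1}} .
$$
Here $R$ is the $R$-matrix of the theory, $e_i$ are the normalized idempotents, $\one$ is the unit, $u$ is the deformation parameter and $\tau$ is the zero mode. The part of the equation polynomial in $z$ determines the functions $w_i$, and the rest gives the $E_k$. For quantum KdV, $R$ is the Stirling series. The equation then resembles the Wiener--Hopf equations found for this model in physics \cite{PM}, which we do not use. The eigenvalues are formal series in $u$ and $\tau$. We give no closed formula for the eigenvectors.

In section 2, we define the operators. In section 3, we give a meaning to the equation above and show that it has a unique solution. In section 4, we integrate the Virasoro constraints of Okounkov and Pandharipande for a target curve, separately for each Young diagram. In section 5, we twist the theory of the curve by a semisimple theory, using the results of Givental and Teleman. The key point is that the twist can be summed exactly by Lagrange inversion.

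In section 6, we take the curve to be elliptic and prove the main result, Theorem \ref{main}. In section 7, we list the first eigenvalues. In section 8, we return to Hurwitz numbers.

\section{Algebra $A_\infty$ and its deformations}

1. For a Young diagram $\lambda$ put $\xi_j=\lambda_j-j+\frac12$, $j\ge1$, and define $Q_r(\lambda)$ by the Laurent expansion
$$
\mathsf Q_\lambda(t)=\sum_{j\ge1}e^{t\xi_j}=\sum_{r\ge0}Q_r(\lambda)\,t^{r-1}.
$$
The first sum converges for $\operatorname{Re}t>0$. One has $Q_0=1$, $Q_1=0$ and $Q_2=|\lambda|-\frac1{24}$. For a polynomial $F(\xi)$ we write
$$
\langle F\rangle_\lambda=\sum_{r\ge0}Q_r(\lambda)F^{(r)}(0).
$$

Let $\varphi_\lambda(\Delta)$ be the eigenvalue of $\W(\Delta)$ on the Schur function $s_\lambda$. By \cite{KO}, the functions $\lambda\mapsto\varphi_\lambda(\Delta)$ form a basis of the polynomial algebra $\C[Q_2,Q_3,\dots]$. We identify this algebra with $A_\infty$ and give $Q_r$ the weight $r$. The functions $Q_r$ separate Young diagrams.

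\medskip

2. Let $\Omega_{g,n}\colon V^{\otimes n}\to H^{\rm even}(\M_{g,n},\C)$ be a cohomological field theory with metric $\eta$ and unit $\one$. We assume that it is \emph{semisimple}. Then $V$ has an orthonormal basis $e_1,\dots,e_N$ with $e_i\cdot e_j=\delta_{ij}\nu_ie_i$ and $\nu_i\ne0$, so that $\one=\sum_i\nu_i^{-1}e_i$. The degree zero part $\omega$ of $\Omega$ vanishes on mixed arguments, and $\omega_{g,n}(e_i,\dots,e_i)=\nu_i^{2g-2+n}$.

Let $\Omega^u$ be obtained from $\Omega$ by multiplying the component in $H^{2j}$ by $u^j$. Teleman's theorem \cite{Te}, in the notation of \cite[\S2]{PPZ}, provides a series $R(z)\in\Id+z\operatorname{End}(V)[[z]]$ with $R(z)R(-z)^*=\Id$ from which $\Omega^u$ is recovered as follows. Put
\begin{gather*}
S(z)=R(uz)^{-1}=\sum_mS_mz^m,\qquad T(z)=z\big(\one-S(z)\one\big),\\
B(z,z')=\frac{\Id-S(z)S(z')^*}{z+z'}=\sum_{k,l}B_{kl}z^kz'^l .
\end{gather*}
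Then $\Omega^u_{g,n}(v_1,\dots,v_n)$ is a sum over stable graphs $\Gamma$, with weights $1/|\Aut\Gamma|$, of push-forwards under the gluing maps $\iota_\Gamma$. One places $S(\psi)v_a$ on the $a$-th leg and $\sum B^{ij}(\psi,\psi')e_i\otimes e_j$ on each edge. At each vertex one places
\begin{equation}\label{vertex}
\sum_{m\ge0}\frac1{m!}\,\pi_{m*}\,\omega\big(\,\cdots,T(\psi),\dots,T(\psi)\big),
\end{equation}
where $T$ occurs $m$ times and $\pi_m$ forgets the corresponding $m$ points.

\medskip

3. Let $\tau=\sum\tau_ie_i$ be a vector of formal variables. Put $K=\C[[u,\tau_1,\dots,\tau_N]]$, and let $\mm$ be its maximal ideal. For a vector space $D$ we write $D_K=D[[u,\tau_1,\dots,\tau_N]]$. On polynomials in the variables $p_{a,i}$, $a\ge1$, $1\le i\le N$, consider the operators
$$
\alpha^i_{-a}=p_{a,i},\qquad \alpha^i_a=a\frac{\partial}{\partial p_{a,i}},\qquad \alpha^i_0=\tau_i .
$$
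For $k\ge0$ and $v\in V$ put
\begin{multline*}
G_k(v)=\sum_{2g-1+n>0}\frac1{n!}\sum_{a_1+\dots+a_n=0}\ \sum_{i_1,\dots,i_n}
:\alpha^{i_1}_{a_1}\cdots\alpha^{i_n}_{a_n}:\\
\times\int_{\M_{g,n+1}}\DR_g(0,a_1,\dots,a_n)\,\psi_0^k\,\Omega^u_{g,n+1}(v,e_{i_1},\dots,e_{i_n}).
\end{multline*}
Here $\DR_g$ is the double ramification cycle, $\psi_0$ belongs to the point carrying $v$, and normal ordering puts derivatives on the right. Only terms with $2g-2+n=k+j$ contribute to the coefficient of $u^j$. The operators $G_k(v)$ preserve the degree $L$, where $\deg p_{a,i}=a$, and they commute \cite{BR}.

After a rescaling with $u^2=\sqrt{-1}\,\hbar$, they are the quantum Hamiltonians of \cite{BR} at $\epsilon=0$. The Hamiltonians with $\epsilon\ne0$ are included as well. They correspond to the product of $\Omega$ with a class $\sum_j\sigma^jc_j(\mathbb E)$, where $\mathbb E$ is the Hodge bundle, and this product is again semisimple.

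\begin{example}\label{kdv}
For $N=1$ and $\Omega=1$ one has $R=1$ and obtains the Hopf hierarchy. At $\tau=0$ its Hamiltonians satisfy $G_ks_\lambda=Q_{k+2}(\lambda)s_\lambda$ \cite{OP1,Du,BR}. In particular $G_1=\W([2])$ is the cut-and-join operator.

For $\Omega=c(\mathbb E)$ one obtains quantum KdV with dispersion parameter $u$. By Mumford's formula,
$$
R(z)=\exp\sum_{m\ge1}\frac{b_{2m}\,z^{2m-1}}{2m(2m-1)}=\exp\Big(\frac z{12}-\frac{z^3}{360}+\cdots\Big),
$$
where $b_{2m}$ are the Bernoulli numbers. At $\tau=0$,
$$
G_1=\W([2])+\frac u{12}\sum_{a\ge1}a^3p_a\frac\partial{\partial p_a}+\frac u{2880}.
$$
A product of two Hodge classes gives quantum ILW, and $R$ is then a product of two rescaled copies of this series.
\end{example}

For an $N$-tuple of diagrams $\bl=(\lambda^1,\dots,\lambda^N)$ put $|\bl|=\sum|\lambda^i|$ and $s_{\bl}=\prod_is_{\lambda^i}(p_{1,i},p_{2,i},\dots)$.

\begin{lemma}\label{diag}
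The operators $G_k(v)$ have a basis of common eigenvectors $\Psi_{\bl}\equiv s_{\bl}\pmod\mm$. Write $G_k(v)\Psi_{\bl}=\eta(v,E_k(\bl))\Psi_{\bl}$ with $E_k(\bl)\in V_K$. Then
\begin{equation}\label{lead}
E_k(\bl)\equiv\sum_i\nu_i^{k+1}Q_{k+2}(\lambda^i)\,e_i\pmod\mm .
\end{equation}
\end{lemma}

\begin{proof}
Modulo $\mm$, the operator $G_k(e_i)$ is $\nu_i^{k+1}$ times the Hopf Hamiltonian in the $i$-th set of variables. Since the $Q_r$ separate diagrams, in each degree some linear combination of the $G_k(e_i)$ has simple spectrum modulo $\mm$. By Hensel's lemma it is diagonalizable over $K$. Every operator commuting with it is diagonal in the same basis.
\end{proof}

\section{Spectral equation}

Fix $\bl$. Call a tuple $w=(w_1,\dots,w_N)$ of elements of $\C[\xi]_K$ \emph{admissible} if $w_i(\xi)\equiv\nu_i\xi\pmod\mm$. For such a tuple,
$$e^{w_i(\xi)/z}=H_i(\xi)\,e^{\nu_i\xi/z},\qquad H_i\in\C[\xi,z^{-1}]_K .$$
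We define the sum over the rows of $\lambda^i$ by differentiating $\mathsf Q_{\lambda^i}$:
$$
\sum_{j\ge1}e^{w_i(\lambda^i_j-j+\frac12)/z}:=H_i(\partial_t)\,\mathsf Q_{\lambda^i}(t)\Big|_{t=\nu_i/z}\ \in\ \C((z^{-1}))_K .
$$
Let $\Xi(z)$ be the vector with these components in the basis $e_i$. The \emph{spectral equation} is
\begin{equation}\label{spec}
R(-uz)\,\Xi(z)=z\one+\tau+O(z^{-1}).
\end{equation}

It is convenient to pass to the inverse function of $w_i$, which we write as
$$
X_i(\sigma)=\frac\sigma{\nu_i}-\sum_{k\ge0}x_k^i\frac{\sigma^k}{k!}.
$$
Admissible tuples correspond bijectively to series $x(z)=\sum x_k^ie_iz^k\in\mm V[z]_K$. Put
\begin{equation}\label{P}
P_l(x)=\sum_ie_i\Big\langle\int_0^{w_i(\xi)}\frac{\sigma^{l+1}}{(l+1)!}\,X_i'(\sigma)\,d\sigma\Big\rangle_{\lambda^i},\qquad l\ge0 .
\end{equation}
This formula also makes sense when the $x_k^i$ are formal variables. It then defines a power series in them whose coefficients are linear combinations of the $Q_r(\lambda^i)$. If $x_k^i$ has weight $1-k$, then $P_l$ is homogeneous of weight $l+2$.

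\begin{lemma}\label{Xi}
One has $\ \Xi(z)=z\one+x(-z)+\sum_{l\ge0}P_l(x)\,z^{-l-1}$.
\end{lemma}

\begin{proof}
Fix $i$ and omit it. Let $f(\xi)$ be $e^{\nu\xi/z}$ times a polynomial in $\xi$. It has a unique primitive $F$ of the same form, and $\sum_jf(\xi_j)=\langle F\rangle_\lambda$. Indeed, for $f=e^{t\xi}$ and $F=e^{t\xi}/t$ this is the definition of the $Q_r$, and one may differentiate in $t$.

For $f=e^{w(\xi)/z}$ this primitive is
$$
F=-e^{\sigma/z}\sum_{m\ge1}(-z)^mX^{(m)}(\sigma),\qquad\sigma=w(\xi),
$$
because the derivative of the right side in $\sigma$ is $e^{\sigma/z}X'(\sigma)$. Separating the value at $\sigma=0$, we get
$$
F=\frac z\nu+\sum_{m\ge1}x_m(-z)^m+\int_0^{w(\xi)}e^{\sigma/z}X'(\sigma)\,d\sigma .
$$
Expand the exponential under the integral. Its constant term contributes $\langle\xi-X(0)\rangle_\lambda=x_0$, and the remaining terms give the $P_l$.
\end{proof}

\begin{theorem}\label{solve}
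For every $\bl$, equation \eqref{spec} has a unique admissible solution. It is equivalent to
\begin{equation}\label{fix}
x(z)=T(z)+S(z)\tau+\sum_{k,l}z^kB_{kl}P_l(x).
\end{equation}
For this solution, the coefficient of $z^{-k-1}$ on the left side of \eqref{spec} is
\begin{equation}\label{calE}
\mathcal E_k(\bl)=\sum_{m\ge0}S_m^*P_{k+m}(x).
\end{equation}
The coefficient of $u^j$ in $\mathcal E_k$ is a polynomial in the $\tau_i$ and $Q_r(\lambda^i)$ which does not depend on $\bl$. It is homogeneous of weight $k+2+j$, where $\tau_i$ has weight $1$.
\end{theorem}

\begin{proof}
Denote by the subscripts $+$ and $-$ the parts of a series with nonnegative and with negative powers of $z$. Since $R(-uz)=S(z)^*=S(-z)^{-1}$, equation \eqref{spec} says that
$$
\Xi_+=S(-z)\Big(z\one+\tau-\big[S(z)^*\Xi_-\big]_+\Big).
$$
The series $[S(z)^*z^{-l-1}]_+$ is the coefficient of $z'^l$ in $\frac{S(z)^*-S(z')^*}{z-z'}$. Multiplication by $S(-z)$ on the left turns this fraction into $-B(-z,z')$. By Lemma \ref{Xi}, the equation becomes
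$$
z\one+x(-z)=S(-z)(z\one+\tau)+\sum_{k,l}(-z)^kB_{kl}P_l(x).
$$
Replacing $z$ by $-z$ gives \eqref{fix}. The negative part of $S(z)^*\Xi$ is $[S(z)^*\Xi_-]_-$, which gives \eqref{calE}.

The coefficients $T_k$, $S_k$ and $B_{kl}$ are constant multiples of $u^{k-1}$, $u^k$ and $u^{k+l+1}$, and $T_0=T_1=0$. So the right side of \eqref{fix} maps $\mm V[z]_K$ to itself and is an $\mm$-adic contraction. Its unique fixed point is obtained by iteration from $x=0$. Give $u$ the weight $-1$. Every iteration then produces coefficients $x_k$ which are homogeneous of weight $1-k$ and are polynomial in the $Q_r(\lambda^i)$ in each order. Hence $\mathcal E_k$ is homogeneous of weight $k+2$.
\end{proof}

Note that $\mathcal E_k(\bl)$ also satisfies the congruence \eqref{lead}, since $x\equiv0\pmod\mm$.

\section{Descendants of a curve}

Let $C$ be a smooth projective curve of genus $h\ge1$, and put $\chi=2-2h$. Denote by
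$$I_{g,n}\colon H^*(C)^{\otimes n}\to H^*(\M_{g,n})[[q]]$$
its Gromov--Witten classes, where $q$ counts the degree. They form a $\mathbb Z/2$-graded cohomological field theory with unit. Since $C$ contains no rational curves, the source of a stable map to $C$ is a stable curve, except for unmarked coverings of a torus by a torus. So descendants may be computed with the $\psi$-classes of $\M_{g,n}$.

Let $Z(x,y,\theta)$ be the generating function of disconnected descendant invariants of $C$. The variables $x_l$ and $y_l$ correspond to the $l$-th descendants of $1$ and of the point class $\pt$. The odd variables $\theta$ correspond to descendants of $H^1(C)$. No variable for the genus is needed, because a nonzero connected invariant of degree $d$ satisfies
\begin{equation}\label{dim}
2g-2+n+d\chi=\sum_{a=1}^n(l_a+\deg_\C\gamma_a),
\end{equation}
where $\gamma_a\psi^{l_a}$ are the insertions.

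We use three results of Okounkov and Pandharipande. The first is the Gromov--Witten/Hurwitz correspondence \cite{OP1}. The other two are Theorems 1 and 2 of \cite{OP2}.

\smallskip
(a) $\displaystyle Z(0,y,0)=\sum_\lambda q^{|\lambda|}\Big(\frac{\dim\lambda}{|\lambda|!}\Big)^\chi\exp\sum_{l\ge0}y_lQ_{l+2}(\lambda)$.

\smallskip
(b) For $k\ge-1$ one has $(\mathcal V_k+\delta_{k,-1}x_0y_0+\mathcal V'_k)Z=0$. Here
$$
\mathcal V_k=\sum_l(l)_{k+1}(x_l-\delta_{l,1})\frac\partial{\partial x_{k+l}}+\sum_l(l+1)_{k+1}\,y_l\frac\partial{\partial y_{k+l}},
$$
where $(l)_r=l(l+1)\cdots(l+r-1)$ and terms with a negative index are omitted. The operator $\mathcal V_k'$ is a linear combination of terms of the types $\theta\partial_\theta$, $\theta\theta$, $xx$, $x\partial_y$, $\partial_y$ and $\partial_y\partial_y$.

\smallskip
(c) The derivative of $Z$ in any odd variable equals $\mathcal V''Z$, where $\mathcal V''$ is a linear combination of terms of the types $x\partial_\theta$, $\theta\partial_y$ and $x\theta$.

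\smallskip
The coefficients of $\mathcal V_k'$ and $\mathcal V''$ will not matter. What matters is that these operators contain neither $\partial_x$ nor multiplication by $y$. In the next lemma, $P_l(\lambda;x)$ is the series \eqref{P} for $N=1$ and $\nu_1=1$.

\begin{lemma}\label{curve}
There is a series $A\in A_\infty[[x,\theta]]$ with constant term $1$ such that
$$
Z=\sum_\lambda q^{|\lambda|}\Big(\frac{\dim\lambda}{|\lambda|!}\Big)^\chi A(\lambda;x,\theta)\,\exp\sum_{l\ge0}y_lP_l(\lambda;x).
$$
\end{lemma}

\begin{proof}
Put
$$X(\sigma)=\sigma-\sum_lx_l\frac{\sigma^l}{l!},\qquad Y(\sigma)=\sum_ly_l\frac{\sigma^{l+1}}{(l+1)!},$$
let $w$ be the inverse function of $X$, and define
$$
F(\xi)=\int_0^{w(\xi)}Y(\sigma)X'(\sigma)\,d\sigma=\sum_{r\ge0}F_r\frac{\xi^r}{r!}.
$$
The vector field $\mathcal V_k$ acts by
$$
\mathcal V_kX=\sigma^{k+1}X',\qquad\mathcal V_kY=\sigma^{k+1}Y'-\delta_{k,-1}y_0,\qquad\mathcal V_kw=-w^{k+1}.
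$$
Hence $\mathcal V_k(YX')=(\sigma^{k+1}YX')'-\delta_{k,-1}y_0X'$. The first term cancels the variation of the upper limit, and $Y(0)=0$. Therefore
$$\mathcal V_kF=-\delta_{k,-1}\,y_0(\xi+x_0).$$
So $\mathcal V_kF_r=0$ for $r\ge2$, and $(\mathcal V_k+\delta_{k,-1}x_0y_0)e^{F_0}=0$.

The functions $\tilde y_l=F_{l+2}$ are linear in $y$ and equal $y_l$ at $x=0$. By homogeneity, the coefficient of each monomial in $x$ is a multiple of a single variable $y_{l'}$, with $l-l'$ determined by the monomial. Thus $y\mapsto\tilde y$ is an invertible change of variables. Write $Z=e^{F_0}\tilde Z(x,\tilde y,\theta)$.

On $\tilde Z$, the operator $\mathcal V_k+\delta_{k,-1}x_0y_0$ acts as the first sum in the definition of $\mathcal V_k$. The derivative $\partial/\partial y_l$ acts as an affine linear combination of the $\partial/\partial\tilde y_r$, with coefficients depending only on $x$. So (b) and (c) express every derivative of $\tilde Z$ in a variable $x$ or $\theta$ as an operator applied to $\tilde Z$. This operator does not lower the total degree in $(x,\theta)$, and its coefficients do not involve $\tilde y$. By induction on this degree,
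$$
\tilde Z=A(x,\theta,\partial_{\tilde y})\,\tilde Z(0,\tilde y,0),
$$
where $A=1+\cdots$ is a series in $x,\theta$ whose coefficients are polynomials in the $\partial/\partial\tilde y_l$.

The function $\tilde Z(0,\tilde y,0)$ is given by (a). On its $\lambda$-th term, $\partial/\partial\tilde y_l$ acts as multiplication by $Q_{l+2}(\lambda)$. Finally,
$$F_0+\sum_l\tilde y_lQ_{l+2}(\lambda)=\langle F\rangle_\lambda=\sum_ly_lP_l(\lambda;x).\qedhere$$
\end{proof}

\section{Twisted generating function}

From now on $y_k\in V$ are vectors of formal variables and $y(z)=\sum y_kz^k$. Put $\mathbf t(z)=\tau\otimes1+y(z)\otimes\pt$ and
$$
\mathcal Z_C(y)=\exp\sum_{2g-2+n>0}\frac1{n!}\int_{\M_{g,n}}(\Omega^u\otimes I)_{g,n}\big(\mathbf t(\psi_1),\dots,\mathbf t(\psi_n)\big).
$$
For $h=1$ we also include in $\mathcal Z_C$ the factor $\prod_{m\ge1}(1-q^m)^{-N}$, which accounts for unmarked coverings by tori.

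Let $Z^{(i)}$ be the function $Z$ in a separate set of variables $x^i,y^i,\theta^i$, after the substitution
$$
q\to\nu_i^{-\chi}q,\qquad x_l\to\nu_i^lx_l^i,\qquad y_l\to\nu_i^{l+1}y_l^i,\qquad\theta_l\to\nu_i^{l+1/2}\theta_l^i .
$$
By \eqref{dim}, this multiplies each connected invariant by $\nu_i^{2g-2+n}$. So $\prod_iZ^{(i)}$ is the generating function of $\omega\otimes I$. The next lemma is Givental's formula \cite{Gi} in our situation.

\begin{lemma}\label{giv}
Put
$$
\mathcal D=\sum_{k,l,i,j}B_{kl}^{ij}\frac{\partial^2}{\partial x_k^i\,\partial y_l^j}.
$$
There is a second order operator $\mathcal D'$ in the odd variables, with constant coefficients divisible by $u$, such that $\mathcal Z_C(y)$ is obtained from $e^{\mathcal D+\mathcal D'}\prod_iZ^{(i)}$ by the substitution
$$
x(z)\to T(z)+S(z)\tau,\qquad y(z)\to S(z)y(z),\qquad\theta\to0 .
$$
\end{lemma}

\begin{proof}
Insert the graph sum for $\Omega^u$ into $\mathcal Z_C$ and use the projection formula. The restriction of $I$ to a boundary stratum is the product of the classes $I$ at the vertices, with the diagonal class of $C$ on each edge. The pull-back of $I$ under the map $\pi_m$ in \eqref{vertex} inserts the class $1$ at the $m$ new points. Since $T(\psi)$ is divisible by $\psi$, the $\psi$-classes at the other points may be replaced by those of the larger moduli space.

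We obtain a sum over stable graphs whose vertices are correlators of $\omega\otimes I$ with additional insertions $T(\psi)\otimes1$. The legs carry $S(\psi)\mathbf t(\psi)$, and the edges carry $B$ times the diagonal class. By Wick's theorem, the exponential of this sum has the stated form. The part $1\otimes\pt+\pt\otimes1$ of the diagonal gives $\mathcal D$, because $B^{ij}_{kl}=B^{ji}_{lk}$. The odd part gives $\mathcal D'$.

The operator formula also contains vertices which are stable only because of $m\ge1$ insertions of $T$. They vanish: $T(z)$ is divisible by $z^2$, while the moduli space has dimension at most $m$. All sums converge $\mm$-adically.
\end{proof}

We recall Good's form of Lagrange inversion \cite{Go}. Let $g(x)$ be a finite vector of power series with coefficients in $\mm$. Let the entries of $x^0$ lie in $\mm$, and let $x^*$ solve $x^*=x^0+g(x^*)$. Then for every power series $H$,
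\begin{equation}\label{good}
\sum_{\mathbf m}\frac1{\mathbf m!}\,\partial_x^{\mathbf m}\big(g(x)^{\mathbf m}H(x)\big)\Big|_{x=x^0}=\frac{H(x^*)}{\det\big(\Id-g'(x^*)\big)},
\end{equation}
where $\mathbf m$ runs over multi-indices.

\begin{theorem}\label{twist}
There is an element $M_h\in(A_\infty^{\otimes N})_K$, congruent to $1$ modulo $\mm$, such that
$$
\mathcal Z_C(y)=\sum_{\bl}q^{|\bl|}\,M_h(\bl)\prod_{i=1}^N\Big(\frac{\dim\lambda^i}{\nu_i^{|\lambda^i|}\,|\lambda^i|!}\Big)^{\chi}\ \exp\sum_{k\ge0}\eta\big(y_k,\mathcal E_k(\bl)\big).
$$
\end{theorem}

\begin{proof}
Apply Lemma \ref{curve} to each factor $Z^{(i)}$ and rescale the variable $\sigma$ by $\nu_i$. Then $\prod_iZ^{(i)}$ is a sum over $\bl$. Apart from $q^{|\bl|}$ and the product displayed in the theorem, its $\bl$-th term is
$$
\mathcal A(x,\theta)\,e^{y\cdot P(x)},\qquad y\cdot P=\sum_l\eta(y_l,P_l),
$$
with $P_l$ given by \eqref{P}. The series $\mathcal A$ has coefficients in $A_\infty^{\otimes N}$ and constant term $1$.

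Apply $e^{\mathcal D'}$ and set $\theta=0$. This replaces $\mathcal A$ by a series $\tilde{\mathcal A}(x)$, still independent of $y$, which equals $1$ at $x=0$, $u=0$. Next apply $e^{\mathcal D}$, letting all derivatives in $y$ act first. The result is
$$
\sum_{\mathbf m}\frac1{\mathbf m!}\,\partial_x^{\mathbf m}\Big(g(x)^{\mathbf m}\,\tilde{\mathcal A}(x)\,e^{y\cdot P(x)}\Big),\qquad g_k(x)=\sum_lB_{kl}P_l(x).
$$
It has to be evaluated at $x^0=T+S\tau$. Modulo any power of $\mm$, only finitely many $g_k$ and $x^0_k$ are nonzero, so \eqref{good} applies. The point $x^*$ is the solution of \eqref{fix}, and we obtain
$$
M_h(\bl)\,e^{y\cdot P(x^*)},\qquad M_h=\frac{\tilde{\mathcal A}(x^*)}{\det(\Id-g'(x^*))}.
$$
The factor $M_h$ does not involve $y$ and is congruent to $1$. In each order it is a polynomial in the $Q_r(\lambda^i)$. By \eqref{calE}, the last substitution $y(z)\to S(z)y(z)$ turns $y\cdot P(x^*)$ into $\sum_k\eta(y_k,\mathcal E_k)$.
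\end{proof}

\section{Eigenvalues}

In this section $C$ is an elliptic curve. For $n\ge1$ its classes are expressed through double ramification cycles:
\begin{equation}\label{graph}
I_{g,n+m}(\pt^{\otimes n},1^{\otimes m})=\sum_\Gamma\frac1{|\Aut\Gamma|}\sum_a\ \prod_e\rho_e\cdot\iota_{\Gamma*}\prod_{i=1}^n\DR_{g_i}(a).
\end{equation}
Here $\Gamma$ runs over connected stable graphs of genus $g$ with exactly $n$ vertices. The $i$-th vertex has genus $g_i$ and carries the $i$-th leg, and the last $m$ legs are distributed arbitrarily. The function $a$ is zero on the legs, takes opposite nonzero integer values on the two halves of each edge, and sums to zero at each vertex.For an edge between two different vertices, let $a$ be the value on the half at the vertex with the smaller number. The weights are
\begin{equation}\label{prop}
\rho_e=\frac a{1-q^a}\ \text{ for such an edge},\qquad\rho_e=\frac{|a|\,q^{|a|}}{1-q^{|a|}}\ \text{ for a loop}.
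\end{equation}

For $m=0$ this is the graph formula used by Oberdieck and Pixton \cite{ObP}. It comes from degenerating $C$ to a cycle of rational curves, with one point condition on each, and applying Li's formula \cite{Li}. A component of the source carrying a marked point gives a double ramification cycle. The other components contribute only if they are totally ramified cylinders. Chains of cylinders form the edges, and summation over their winding numbers gives \eqref{prop}.

The case $m>0$ follows by pull-back, since the pull-back of $\DR_g(a)$ is $\DR_g(a,0)$. The only exception is $g=0$, $n\le2$. There both sides equal $1$ for $n=1$ and $0$ for $n=2$.

\begin{lemma}\label{trace}
There is an invertible series $c\in K[[q]]$, independent of $y$, such that
$$
\mathcal Z_C(y)=c\cdot\Tr\Big(q^L\exp\sum_{k\ge0}G_k(y_k)\Big).
$$
\end{lemma}

\begin{proof}
The functional $\mathcal O\mapsto\Tr(q^L\mathcal O)/\Tr q^L$ obeys Wick's theorem. For $a\ne0$ it sends $\alpha_a^i\alpha_{-a}^j$ to $\delta_{ij}\,a/(1-q^a)$, and it sends $:\alpha_a^i\alpha^j_{-a}:$ to $\delta_{ij}|a|q^{|a|}/(1-q^{|a|})$. These are the weights \eqref{prop}. The zero modes $\alpha^i_0=\tau_i$ are scalars.

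So the connected part of its value on $G_{k_1}(v_1)\cdots G_{k_n}(v_n)$ is a sum over the graphs in \eqref{graph}, the extra legs being the zero modes. The factors $\delta_{ij}$ on the edges assemble the classes $\Omega^u$ at the vertices into $\iota_\Gamma^*\Omega^u$. By \eqref{graph} and the projection formula, the connected part equals
$$
\sum_{g,m}\frac1{m!}\int_{\M_{g,n+m}}\Omega^u_{g,n+m}(v_1,\dots,v_n,\tau^{\otimes m})\,I_{g,n+m}(\pt^{\otimes n},1^{\otimes m})\prod_{i=1}^n\psi_i^{k_i}.
$$
Thus the logarithms of $\mathcal Z_C$ and of the trace have the same terms of positive degree in $y$.
\end{proof}

\begin{theorem}\label{main}
Let $\Omega$ be a semisimple cohomological field theory, and let $\bl$ be an $N$-tuple of Young diagrams. There is a unique admissible tuple $w$ satisfying \eqref{spec}, and for it
$$
R(-uz)\sum_{i=1}^Ne_i\sum_{j\ge1}e^{w_i(\lambda^i_j-j+\frac12)/z}=z\one+\tau+\sum_{k\ge0}E_k(\bl)\,z^{-k-1},
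$$
where $\eta(v,E_k(\bl))$ is the eigenvalue of $G_k(v)$ on $\Psi_{\bl}$.
\end{theorem}

\begin{proof}
By Theorem \ref{solve}, we have to show that $E_k=\mathcal E_k$. Write $c=\sum c_rq^r$ and compare the coefficients of $q^d$ in Theorem \ref{twist} and Lemma \ref{trace}. Since $\chi=0$,
$$
\sum_{|\bl|=d}M_1(\bl)\,e^{\sum_k\eta(y_k,\mathcal E_k(\bl))}=\sum_{|\bm|\le d}c_{d-|\bm|}\,e^{\sum_k\eta(y_k,E_k(\bm))}.
$$
Both sums are finite. Exponentials of distinct linear forms in $y$ are linearly independent over the fraction field of $K$. On the left, the coefficients are nonzero, and the linear forms are distinct already modulo $\mm$. So for each $\bl$ there is a $\bm$ such that $\mathcal E_k(\bl)=E_k(\bm)$ for all $k$. Both $\mathcal E_k$ and $E_k$ satisfy \eqref{lead}, hence $\bm=\bl$.
\end{proof}

Together with Theorem \ref{solve}, this gives the following statement. For $\Omega=c(\mathbb E)$ it is the conjecture of \cite{IR}.

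\begin{corollary}\label{shifted}
As a function of $\bl$, the coefficient of $u^j$ in the eigenvalue of $G_k(v)$ belongs to $A_\infty^{\otimes N}[\tau]$. It is homogeneous of weight $k+2+j$.
\end{corollary}

So the deformation changes the eigenvectors but not the algebra.

\begin{corollary}
Let $U$ be the operator $s_{\bl}\mapsto\Psi_{\bl}$. The $\mm$-adically closed $K$-algebra generated by the $G_k(v)$ is isomorphic to $(A_\infty^{\otimes N})_K$. It has the topological basis
$$U\big(\W(\Delta^1)\otimes\dots\otimes\W(\Delta^N)\big)U^{-1},$$
with the structure constants of $A_\infty^{\otimes N}$.
\end{corollary}

\begin{proof}
By Corollary \ref{shifted} and \eqref{lead}, the eigenvalues of the $G_k(e_i)$ lie in $(A_\infty^{\otimes N})_K$ and generate it modulo $\mm$. Hence they generate it topologically.
\end{proof}

\section{First few eigenvalues}

We put $\tau=0$ and expand the equation of Theorem \ref{main} in $u$. Let $R(z)=\Id+R_1z+\cdots$. For any $\Omega$, the coefficient of $u$ in $\eta(e_i,E_k)$ is
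\begin{multline*}
\binom{k+2}2\nu_i^{k+3}\,\eta(e_i,R_1\one)\,Q_{k+3}(\lambda^i)\\
+\sum_jR_1^{ij}\Big(\nu_i^{k+1}\nu_j\,Q_{k+1}(\lambda^i)\,Q_2(\lambda^j)-\nu_j^{k+2}Q_{k+3}(\lambda^j)\Big).
\end{multline*}

For quantum KdV, $R(-uz)=1-\frac{uz}{12}+\frac{u^2z^2}{288}+\cdots$. The nonnegative powers of $z$ give
$$
w(\xi)=\xi+\frac u{24}\big(\xi^2+2Q_2\big)+\frac{u^2}{1728}\big(5\xi^3+6Q_2\xi+6Q_3\big)+O(u^3).
$$
The negative powers then give
\begin{align*}
E_k={}&Q_{k+2}+\frac u{24}\Big(k(k+3)Q_{k+3}+2Q_2Q_{k+1}\Big)\\
&+\frac{u^2}{3456}\,k(k+4)(3k^2+16k+17)\,Q_{k+4}\\
&+\frac{u^2}{288}\Big((k^2+2k-1)Q_2Q_{k+2}+Q_3Q_{k+1}+Q_2^2Q_k\Big)+O(u^3).
\end{align*}
The term linear in $u$ is the one found in \cite{IR}.

For KdV each $G_k$ is a polynomial in $u$, because $c_j(\mathbb E)=0$ for $j>g$. So for each $\lambda$ these series converge for small $u$ and are branches of algebraic functions.

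\begin{example}
For $k=1$,
$$
E_1=Q_3+\frac u{12}\big(2Q_4+Q_2^2\big)+\frac{u^2}{96}\big(5Q_5+Q_2Q_3\big)+O(u^3).
$$
For $\lambda=[2]$ this equals $1+\big(\frac5{12}+\frac1{2880}\big)u+\frac{u^2}{32}+\cdots$. On the other hand, on the span of $p_1^2$ and $p_2$ the operator $G_1$ of Example \ref{kdv} has the eigenvalues $\big(\frac5{12}+\frac1{2880}\big)u\pm\sqrt{1+u^2/16}$.
\end{example}

\begin{example}
For the empty diagram, $Q_2=-\frac1{24}$, $Q_4=\frac7{5760}$ and $Q_6=-\frac{31}{967680}$. The coefficient of $u^2$ in $E_2$ is then $-\frac1{120960}$. By the definition of $G_2$ it must equal $-\int_{\M_{3,1}}\psi^2c_2(\mathbb E)c_3(\mathbb E)$, in agreement with the known value of this integral \cite{GP}.
\end{example}

\section{Hurwitz numbers}

Let $C$ again have any genus $h\ge1$. By the Frobenius formula,
$$
H_{h,d}(\Delta)=\sum_{|\lambda|=d}\Big(\frac{\dim\lambda}{d!}\Big)^\chi\varphi_\lambda(\Delta)
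$$
is the Hurwitz number of possibly disconnected coverings of $C$ of degree $d$ with ramification $\Delta$ over one point. As in \cite{MMN}, the diagram $\Delta$ is completed by rows of length one, with the corresponding binomial factor. We extend $H_{h,d}$ linearly to $A_\infty$. Its values on products of diagrams are the Hurwitz numbers with several branch points.

\begin{theorem}\label{hur}
For any $k_1,\dots,k_n\ge0$ and $v_1,\dots,v_n\in V$, the coefficient of $q^d$ in the derivative of $\mathcal Z_C$ at $y=0$ along the directions $v_1z^{k_1},\dots,v_nz^{k_n}$ equals
$$
\sum_{d_1+\dots+d_N=d}\ \prod_{i=1}^N\nu_i^{-\chi d_i}\cdot\big(H_{h,d_1}\otimes\dots\otimes H_{h,d_N}\big)\Big(M_h\prod_{a=1}^n\eta(v_a,E_{k_a})\Big).
$$
In each order in $u$ and $\tau$, the argument is a finite linear combination of $N$-tuples of Young diagrams which does not depend on $d$.
\end{theorem}

\begin{proof}
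Differentiate the formula of Theorem \ref{twist}, and use Theorem \ref{main} and Corollary \ref{shifted}.
\end{proof}

For $\Omega=1$ and $\tau=0$ this is the correspondence of \cite{OP1}, in which the $k$-th descendant of a point is replaced by the completed cycle $Q_{k+2}$. In general the completed cycle is replaced by the eigenvalue $E_k$, which is the same for all curves $C$.

For example, let $\Omega$ be the Gromov--Witten theory of a Fano variety $\mathcal X$ with semisimple quantum cohomology, such as a projective space. By the product formula \cite{Be}, $\Omega\otimes I$ is the theory of $\mathcal X\times C$. Theorem \ref{hur} then expresses through Hurwitz numbers all its ancestor invariants with insertions from the fibers over points of $C$, in all genera and degrees.

\begin{thebibliography}{99}

\bibitem{Be} K.~Behrend, \emph{The product formula for Gromov--Witten invariants}, J. Algebraic Geom. 8 (1999), 529--541.

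\bibitem{BR} A.~Buryak, P.~Rossi, \emph{Double ramification cycles and quantum integrable systems}, Lett. Math. Phys. 106 (2016), 289--317.

\bibitem{Du} B.~Dubrovin, \emph{Symplectic field theory of a disk, quantum integrable systems, and Schur polynomials}, Ann. Henri Poincar\'e 17 (2016), 1595--1613.

\bibitem{FJMM} B.~Feigin, M.~Jimbo, T.~Miwa, E.~Mukhin, \emph{Finite type modules and Bethe ansatz for quantum toroidal $\mathfrak{gl}_1$}, Comm. Math. Phys. 356 (2017), 285--327.

\bibitem{GP} E.~Getzler, R.~Pandharipande, \emph{Virasoro constraints and the Chern classes of the Hodge bundle}, Nuclear Phys. B 530 (1998), 701--714.

\bibitem{Gi} A.~Givental, \emph{Gromov--Witten invariants and quantization of quadratic Hamiltonians}, Mosc. Math. J. 1 (2001), 551--568.

\bibitem{Go} I.~J.~Good, \emph{Generalizations to several variables of Lagrange's expansion, with applications to stochastic processes}, Proc. Cambridge Philos. Soc. 56 (1960), 367--380.

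\bibitem{IR} J.-W.~van Ittersum, G.~Ruzza, \emph{Quantum KdV hierarchy and shifted symmetric functions}, Int. Math. Res. Not. (2025).

\bibitem{IK} V.~Ivanov, S.~Kerov, \emph{The algebra of conjugacy classes in symmetric groups, and partial permutations}, J. Math. Sci. 107 (2001), 4212--4230.

\bibitem{KO} S.~Kerov, G.~Olshanski, \emph{Polynomial functions on the set of Young diagrams}, C. R. Acad. Sci. Paris S\'er. I 319 (1994), 121--126.

\bibitem{Li} J.~Li, \emph{A degeneration formula of GW-invariants}, J. Differential Geom. 60 (2002), 199--293.

\bibitem{Lit} A.~Litvinov, \emph{On spectrum of ILW hierarchy in conformal field theory}, JHEP 11 (2013), 155.

\bibitem{MMN} A.~Mironov, A.~Morozov, S.~Natanzon, \emph{Algebra of differential operators associated with Young diagrams}, J. Geom. Phys. 62 (2012), 148--155.

\bibitem{ObP} G.~Oberdieck, A.~Pixton, \emph{Holomorphic anomaly equations and the Igusa cusp form conjecture}, Invent. Math. 213 (2018), 507--587.

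\bibitem{OP1} A.~Okounkov, R.~Pandharipande, \emph{Gromov--Witten theory, Hurwitz theory, and completed cycles}, Ann. of Math. 163 (2006), 517--560.

\bibitem{OP2} A.~Okounkov, R.~Pandharipande, \emph{Virasoro constraints for target curves}, Invent. Math. 163 (2006), 47--108.

\bibitem{PPZ} R.~Pandharipande, A.~Pixton, D.~Zvonkine, \emph{Relations on $\M_{g,n}$ via $3$-spin structures}, J. Amer. Math. Soc. 28 (2015), 279--309.

\bibitem{PM} M.~Pustilnik, K.~A.~Matveev, \emph{Fate of classical solitons in one-dimensional quantum liquids}, Phys. Rev. B 92 (2015), 195146.

\bibitem{RY} G.~Ruzza, D.~Yang, \emph{On the spectral problem of the quantum KdV hierarchy}, J. Phys. A 54 (2021), 374001.

\bibitem{Te} C.~Teleman, \emph{The structure of 2D semi-simple field theories}, Invent. Math. 188 (2012), 525--588.

\end{thebibliography}

\end{document}
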